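\documentclass{article}
\usepackage[british]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\AAA}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\fl}{\mathfrak{l}}
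\newcommand{\fm}{\mathfrak{m}}
\newcommand{\pH}{{}^p\mathcal{H}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\muP}{\mu Perv}
\newcommand{\al}[1]{\langle #1\rangle}

\title{Contact Transformations and Perverse Microsheaves\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kashiwara quantised complex contact manifolds in 1996, and C\^ot\'e, Kuo, Nadler and Shende constructed the corresponding stack of perverse microsheaves. We construct the \'etale counterpart. Every contact variety in characteristic $p>2$ carries a canonical abelian stack of perverse microsheaves, with characteristic cycles and arbitrary wild ramification. On the way, we prove a Darboux theorem in the \'etale topology and quantise all local contact transformations.
\end{abstract}

\section{Introduction}
Let $Y$ be a complex contact manifold. Darboux's theorem identifies it locally with a projectivised cotangent bundle $P^*X$, and every change of such coordinates acts on the microlocal categories of D-modules and of sheaves (see \cite[Ch.~VII]{KS}). Kashiwara \cite{Kas} glued the categories of microdifferential modules to a stack on $Y$. For perverse sheaves, the local theory is in \cite{Was,GMV}, and the global statement is:

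\begin{theorem}[C\^ot\'e--Kuo--Nadler--Shende, \cite{CKNS}]\label{thm_complex}
Every complex contact manifold carries a canonical stack of abelian categories which is locally equivalent to the stack of microlocal perverse sheaves on $P^*X$.
\end{theorem}

Thus microlocal sheaf theory belongs to contact geometry, and does not depend on a base $X$. We prove that the same is true for \'etale sheaves in characteristic $p$.

In that setting, the singular support and the characteristic cycle were defined by Beilinson \cite{Bei} and Saito \cite{Sai}. Saito, Xiong and Yang \cite{SXY} recently recovered both from an \'etale version of $\mu hom$. These invariants are preserved by the Radon transform (\cite{Bei,Sai}) and, by a theorem of Zhou \cite{Zho24} modelled on that of Brylinski--Malgrange, by the Fourier transform of monodromic sheaves. All these results take place on cotangent bundles, and the two transformations are global and linear. The methods behind Theorem \ref{thm_complex} are not available for going further: there are no real cut-offs, singular supports need not be Lagrangian (\cite{Bei}), and vanishing cycles depend on the test function (\cite{Zho23}).

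Let $k$ be algebraically closed of characteristic $p>2$, and let $\Lambda$ be a finite quotient of the ring of integers of a finite extension of $\mathbf{Q}_\ell$, $\ell\neq p$. For a complex $F$ on a smooth variety $X$, write $ss(F)$ and $cc(F)$ for the projectivisations, in $P^*X$, of its singular support and characteristic cycle. For $\xi\in P^*_xX$, let $Perv(X,\xi)$ be the category of \'etale germs at $x$ of perverse sheaves with $ss(F)\cap P^*_xX\subseteq\{\xi\}$, modulo the constant ones.

\begin{theorem}[Theorem \ref{thm_text}]\label{thm_main}
Every contact variety $Y$ of dimension $2m+1$ over $k$ carries a canonical stack $\muP_Y$ of $\Lambda$-linear abelian categories on its \'etale site. It is compatible with pullback along \'etale contact maps, and has the following properties.

1) Every object $M$ has an effective $m$-cycle $cc(M)$, additive in short exact sequences, whose support is the support of $M$. In particular, every object has finite length.

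2) For $Y=P^*X$, there is an exact functor $\mu$ to $\muP(P^*X)$ from perverse sheaves on $X$ twisted by half-forms, with $cc(\mu F)=cc(F)$. It is compatible with \'etale localisation on $X$. Given a volume form near $x$, it identifies $Perv(X,\xi)$ with the category of germs at $\xi$ of objects whose support is quasi-finite over $X$.

3) On any $Y$, every germ of an object is of the kind described in 2), for a suitable \'etale contact map from a neighbourhood to $P^*\AAA^{m+1}$.

4) Let $L\subseteq Y$ be a smooth connected closed Legendrian. A square root of the determinant of its normal bundle defines an exact fully faithful functor from local systems on $L$ to $\muP(Y)$. A local system with stalks of length $d$ goes to an object with cycle $d\cdot[L]$.
\end{theorem}

The twist in 2) is recalled in \S\ref{sec_proof}; a square root of the canonical bundle removes it. The theorem applies to odd dimensional projective spaces. It also applies to $W\times\AAA^1$ for any exact symplectic variety $W$, for instance a conical symplectic resolution of weight prime to $p$. The construction involves no choices, so the contact automorphisms of $Y$ act on $\muP(Y)$, and so does Frobenius if $Y$ is defined over a finite field.

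Two ingredients can be stated without microsheaves. The first provides the local coordinates. Its proof is the only place where we need the characteristic to be positive.

\begin{theorem}[Theorem \ref{thm_darboux}]
Every contact variety of dimension $2m+1$ over $k$ is \'etale locally isomorphic to $P^*\AAA^{m+1}$.
\end{theorem}

\begin{theorem}[Corollary \ref{cor_qct}]\label{thm_qct}
Let an \'etale local contact transformation from $(P^*X,\xi)$ to $(P^*X',\xi')$ carry a closed germ $L$ of dimension at most $m$ to $L'$. Assume $L$ and $L'$ are quasi-finite over $X$ and $X'$. Then the subcategories of $Perv(X,\xi)$ and $Perv(X',\xi')$ defined by $ss\subseteq L$ and $ss\subseteq L'$ are equivalent, compatibly with characteristic cycles.
\end{theorem}

Here $L$ need not be Legendrian, and no tameness is assumed. We do not treat $p=2$, rational coefficients or a derived version, and we do not compare our Hom sheaves with the $\mu hom$ of \cite{SXY}.

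The proof goes as follows. When the support is in generic position for a Legendrian fibration, a microsheaf is an ordinary sheaf on a vanishing topos. The use of generic position goes back to Kashiwara--Kawai \cite{KK}, and is central in \cite{Was}. Two transversal fibrations are related by a local Radon transform, defined by Deligne's nearby cycles over a general base. We prove that it is an equivalence by comparison with the global Radon transform, which is also the main tool of \cite{Bei,Sai,Zho24}. To glue, these equivalences must compose coherently. We take as kernel the Kummer sheaf of a square root of the leading term of the Bergman kernel (cf.\ \cite{Fef}), and degenerate to the Heisenberg group, where two signs cancel. This is a non-linear form of the canonical intertwiners in the geometric Weil representation \cite{GH,LL}.

In \S\ref{sec_prelim}, we prove the Darboux theorem and define microsheaves for one fibration. In \S\ref{sec_two}, we compare two fibrations, and in \S\ref{sec_norm} we normalise the kernels. The gluing is done in \S\ref{sec_proof}. The Appendix collects what we use about characteristic cycles and vanishing topoi.

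\subsection*{Conventions}
The field $k$ and the ring $\Lambda$ are as above. We fix $m\geq1$ and put $n=m+1$. Varieties are separated and of finite type over $k$, and points are closed points. The words ``locally'', ``near'' and ``neighbourhood'' refer to the \'etale topology. All sheaf-theoretic functors are derived. Local systems have finite stalks. We write $X_{(x)}$ for the strict localisation, and $F_{(x)}$ for the restriction of $F$ to it.

For a unit $g$, $\CK(g)$ is the rank one sign local system of the double cover $\sqrt g$. A square root of $g$ trivialises it, and the opposite root gives the opposite trivialisation. For a function $g$ and $e\in\ZZ/2$, $\CK^e(g)$ is the extension by zero of $\CK(g)^{\otimes e}$ from $\{g\neq0\}$.

For a map $T\to B$, $B\al{T}$ is its vanishing topos, with projections $\tau$ to $T$ and $q$ to $B$. A complex $N$ on it has a fibre $N_y$ at each point $y\in T$, which is a complex on the strict localisation of $B$ at the image of $y$. The labels (S1), (S2) and (V1)--(V4) refer to the Appendix.

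\section{Preliminaries on contact varieties and germs of sheaves}\label{sec_prelim}

\begin{definition}
A \underline{contact variety} is a smooth variety $Y$ of pure dimension $2m+1$ with a line subbundle $\CL\subseteq\Omega^1_Y$ such that, for a local generator $\alpha$, $d\alpha$ is non-degenerate on $\CH=\ker\alpha$. A \underline{contact map} is an \'etale map preserving $\CL$. A \underline{polarisation} of a contact variety $U$ is a smooth map $\pi:U\to X$ to a smooth variety of dimension $n$, with $\CL\subseteq\pi^*\Omega^1_X$.
\end{definition}

A polarisation defines a map $\xi:U\to P^*X$. It pulls a contact form back to a contact form, so its differential is injective, and it is a contact map. We use it to regard $ss(F)$ and $cc(F)$ as living on $U$. The kernel $\fl$ of $d\pi$ is a Lagrangian subbundle of $\CH$. Two polarisations are \underline{transversal} if these subbundles are. A polarisation is \underline{generic} for a closed subset $L$ if $\pi|_L$ is quasi-finite. Both conditions are open.

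\begin{theorem}\label{thm_darboux}
Near every point $y$ of a contact variety, there are \'etale coordinates $t,u_1,\dots,u_m$, $v_1,\dots,v_m$, vanishing at $y$, such that $dt-v\cdot du$ generates $\CL$.
\end{theorem}

We call these \underline{Darboux coordinates}. The formal part of the proof is the usual Gray--Moser step; for truncated power series, see \cite{Skr}. The use of $p$-th powers to turn a differential equation into an algebraic one is a well-known device.

\begin{proof}
Let $\alpha$ generate $\CL$, and let $\fm$ be the maximal ideal of $\widehat\CO_y$. We look for formal coordinates and a unit $w$ such that $\beta=w\alpha-dt+v\cdot du$ vanishes.

Choose coordinates with $\alpha=dt$ at $y$. Then $\alpha\equiv dt+\gamma$ modulo $\fm^2$, where $\gamma$ has linear coefficients. As $p\neq2$, $\gamma$ is determined by $d\gamma$ up to the differential of a quadratic form, which can be absorbed in $t$. Multiples of $dt$ can be absorbed in $w$. What remains is the form $d\gamma$ on $\CH_y$, which is non-degenerate. So a linear change of coordinates achieves $\beta\equiv0$ modulo $\fm^2$.

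Suppose $\beta\equiv0$ modulo $\fm^N$, with $N\geq2$. Write $\beta=a\alpha+b\cdot dv-c\cdot du$, with $a,b_i,c_i\in\fm^N$. Replacing $(w,t,u,v)$ by $(w-a,\ t+v\cdot b,\ u+b,\ v+c)$ replaces $\beta$ by $c\cdot db$, which vanishes modulo $\fm^{2N-1}$. The process converges to a formal solution.

Now let $z_1,\dots,z_{2m+1}$ be \'etale coordinates at $y$. Each of the formal unknowns $f\in\{w,t,u_i,v_i\}$ can be written as $f=\sum_I f_I^pz^I$, where $0\leq I_j<p$. Then $df=\sum_If_I^p\,d(z^I)$, so $\beta=0$ is a system of polynomial equations in the $f_I$ with coefficients in $\CO_y$. By Artin approximation \cite{Art}, it has a solution in the henselisation which agrees with the formal one modulo $\fm^2$.
\end{proof}

Given Darboux coordinates and a quadratic form $Q(u)$, put
\[
v_Q=v-\nabla Q(u),\qquad \pi_Q=(t-Q(u)-u\cdot v_Q,\ v_Q).
\]
This is a polarisation, transversal to $(t,u)$. It is the projection to the space of hyperplanes in the affine space with coordinates $(t-Q(u),u)$.

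\begin{lemma}\label{lem_generic}
Let $L$ be closed of dimension at most $m$, and let finitely many Lagrangian subspaces of $\CH_y$ be given. For general $Q$, the polarisation $\pi_Q$ is generic for $L$ near $y$, and is transversal at $y$ to the given subspaces.
\end{lemma}

\begin{proof}
The fibre through $y$ is $\{t=Q(u),\ v=\nabla Q(u)\}$. Its tangent space is a general Lagrangian subspace. It has finitely many points with $u=0$. For a point with $u\neq0$, lying on it imposes at least $m$ independent conditions on $Q$. As $\dim L\leq m$, the fibre meets $L$ in a finite set for general $Q$.
\end{proof}

We now turn to sheaves. Let $X$ be smooth of dimension $n$. A \underline{germ} at $x$ is an object $F$ of $D^b_c(X_{(x)},\Lambda)$. It spreads out to a neighbourhood, so perversity, $ss$ and $cc$ make sense for germs. We say that $F$ is \underline{reduced} if $F_x=0$, and in \underline{generic position} if $ss(F)\cap P^*_xX$ is finite. A morphism is a \underline{microlocal isomorphism} at $\xi$ if $\xi$ is not in $ss$ of its cone.

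Let $\overline F$ be the cone of the map to $F$ from the constant complex $F_x$. It is reduced. There is no nonzero map from a constant germ to a reduced one. By (S1), a germ with $ss\cap P^*_xX=\emptyset$ is constant; if it is also reduced, it is zero.

\begin{lemma}\label{lem_germs}
Let $F$ be a germ in generic position.

1) If $F$ is reduced, so are all $\pH^i(F)$. If moreover $\pH^i(F)$ is constant for $i\neq0$, then $F$ is perverse.

2) If $F$ is perverse, so is $\overline F$.

3) If $F$ is reduced and perverse, it is an ordinary sheaf placed in degree $-n$.

4) The perverse kernel and cokernel of a map between germs as in 3) are reduced, and agree with the ordinary kernel and cokernel.
\end{lemma}

\begin{proof}
Suppose first that $F$ is perverse. Choose a smooth map $g:X\to\AAA^m$ such that no covector of $ss(F)$ over $x$ vanishes on the tangent line to the fibre. The same then holds near $x$, so $g$ is universally locally acyclic for $F$. By the t-exactness of nearby cycles, applied to one coordinate at a time, $F[-m]$ restricts to a perverse sheaf on each closed fibre. Hence $F$ lies in degrees $-n$ and $1-n$, and the support of $\CH^{1-n}(F)$ is quasi-finite over $\AAA^m$.

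For general $F$, the spectral sequence computing $F_x$ from the stalks of the $\pH^i(F)$ therefore has two adjacent columns, and degenerates. This gives 1), and 2) follows by applying 1) to $\overline F$.

For 3), let $C$ be any geometric fibre of $X_{(x)}\to\AAA^m_{(g(x))}$. Local acyclicity gives $R\Gamma(C,F)=F_x=0$. As $C$ is a limit of affine curves, $H^2(C,\CH^{-n}(F))=0$, so $H^0(C,\CH^{1-n}(F))=0$. The sheaf $\CH^{1-n}(F)|_C$ has zero dimensional support, hence vanishes. For 4), apply 1) and 3) to the cone.
\end{proof}

Let $\CP(\xi)$ be the category of reduced perverse germs with $ss\cap P^*_xX\subseteq\{\xi\}$. By the lemma it is abelian, and $F\mapsto\overline F$ is an equivalence $Perv(X,\xi)\to\CP(\xi)$.

\begin{definition}
Let $\pi:U\to X$ be a polarisation. A complex $M$ on $X\al U$ is a \underline{microsheaf} for $\pi$ if $M_y\in\CP(\xi(y))$ for every $y$, and if $M$ locally has a \underline{presentation}. The latter consists of a perverse sheaf $G$ on a variety \'etale over $X$ through which $U$ factors, and a map $q^*G\to M$ whose fibre at every $y$ is a microlocal isomorphism at $\xi(y)$.
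\end{definition}

\begin{proposition}\label{prop_chart}
1) Microsheaves for $\pi$ form a stack $\CM_\pi$ of abelian categories on $U$. Each $M$ has an effective cycle $cc(M)$ whose germ at $y$ is $cc(M_y)$. It is additive, its support is $\{y:M_y\neq0\}$, and $\pi$ is generic for this support.

2) The functor $M\mapsto M_y$ from the stalk $\CM_{\pi,y}$ to $\CP(\xi(y))$ is exact and fully faithful. If $G$ is a spreading out of $M_y$, the identity of $M_y$ extends to a presentation $q^*G\to M$ near $y$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_germs} and (V1), a microsheaf is an ordinary sheaf in degree $-n$. The defining conditions are local, so we have a stack. The cycles $cc(G)$ of presentations have the stated germs, so they glue.

Let $G$ spread out $M_y$. We may assume it is perverse, lies in degree $-n$, and is in generic position everywhere. By (V3), the identity extends to $\gamma:q^*G\to M$ near $y$. Again by (V3), any given presentation factors near $y$ through $\gamma$ and a map $G_0\to G$. This map is a microlocal isomorphism at $\xi(y)$, hence at all nearby points. So $\gamma$ is a presentation.

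Let $y'$ be a nearby point, with image $x'$. The map $\gamma_{y'}$ factors through $G_{(x')}\to\overline{G_{(x')}}$, which is a surjection of sheaves with constant kernel. The cokernel of $\overline{G_{(x')}}\to M_{y'}$ lies in $\CP(\xi(y'))$, and its $ss$ misses $\xi(y')$, so it is zero. Hence $\gamma$ is surjective, and $\ker\gamma_{y'}$ is a perverse germ whose $ss$ misses $\xi(y')$. A map from this kernel to an object of $\CP(\xi(y'))$ has constant perverse image, so it is zero. Thus $\Hom(M,N)=\Hom(q^*G,N)$ for every microsheaf $N$ on a small neighbourhood of $y$. Full faithfulness follows from (V3).

Finally, near $y$ a map $f:M\to M'$ is covered by a map $G\to G'$ of such presentations. By Lemma \ref{lem_germs}.4, the ordinary kernel and cokernel of $f$ have fibres in the categories $\CP$, and those of $G\to G'$ are also the perverse ones. The latter present the former, because a microlocal isomorphism of perverse germs at $\xi$ is an isomorphism modulo the Serre subcategory of germs whose $ss$ misses $\xi$. This proves that $\CM_\pi$ is abelian and that $M\mapsto M_y$ is exact.
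\end{proof}

For a closed subset $L$, we write $\CM_{\pi,L}$ for the substack of objects supported in $L$.

\section{The case of two polarisations}\label{sec_two}
Let $\pi_i:U\to X_i$ be polarisations. Put $X_{ji}=X_j\times X_i$, and write $x_i=\pi_i(y)$ when a point $y$ is fixed.

For complexes $A_i$ on $X_{i,i-1}\al U$, let $[A_j,\dots,A_1]$ be the direct image on $X_{j0}\al U$ of the tensor product of their pullbacks to $(X_j\times\dots\times X_0)\al U$. We allow $X_0$ to be a point, and write $A_2\circ A_1=[A_2,A_1]$. By (V2), the fibres are given by the same formula on strict localisations. Below, all $A_i$ have constructible fibres, and all but possibly the rightmost have finite Tor-dimension.

The base change and projection maps define \underline{contractions}
\[
[\dots,[A_{i'},\dots,A_i],\dots]\longrightarrow[\dots,A_{i'},\dots,A_i,\dots].
\]
They are natural in the $A_i$, nested contractions compose, and disjoint contractions commute. We call a pair $(A_2,A_1)$ good if, at each point, the tensor product of the fibres is good for the projection to $X_{20}$, in the sense of the Appendix. By Lemma \ref{lem_good}, the contraction of a good pair is an isomorphism.

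Suppose $\pi_1$ and $\pi_2$ are transversal. Then $U\to X_{21}$ is unramified, so locally $U$ is a smooth divisor $\phi=0$ in a variety $Z$ \'etale over $X_{21}$. In $\Omega^1_U$ we have $\pi_1^*\Omega^1_{X_1}\cap\pi_2^*\Omega^1_{X_2}=\CL$. Hence the partial differentials $d_2\phi=-d_1\phi$ on $U$ generate $\CL$.

\begin{definition}
A \underline{kernel of type $e$}, for $e\in\ZZ/2$, is a complex on $X_{21}\al U$ which is locally on $U$ isomorphic to $q^*\CK^e(\phi)[n]$.
\end{definition}

This does not depend on $\phi$, as units are locally squares. By (V3), the sheaf of endomorphisms of a kernel is the constant sheaf $\Lambda$ on $U$.

\begin{lemma}[stationary phase]\label{lem_phase}
Let $\pi_1,\pi_2,\pi_3$ be pairwise transversal, and let $K_{21},K_{32}$ be kernels of types $e,e'$. Then $(K_{32},K_{21})$ is good, and $K_{32}\circ K_{21}$ is a kernel of type $e+e'+m$.
\end{lemma}

\begin{proof}
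Choose coordinates $(s,u)$ on $X_2$ with $\xi_2(y)=[ds]$. By the implicit function theorem, we may use equations $\phi_{21}=s-f(u,x_1)$ and $\phi_{32}=g(u,x_3)-s$. In $P^*X_2$, the fibres of $\pi_1$ and $\pi_3$ are the graphs of the 1-jets of $f(\cdot,x_1)$ and $g(\cdot,x_3)$. Transversality says that the critical point of $g-f$ in $u$ is non-degenerate. The Morse lemma with parameters gives
\[
\phi_{21}+\phi_{32}=\theta(x_3,x_1)+z_1^2+\dots+z_m^2,
\]
where $a=\phi_{21}$ and $z_1,\dots,z_m$ are coordinates relative to $X_{31}$. The variety $U$ maps to the locus $a=z=\theta=0$, on which $d_1\theta=d_1\phi_{21}\neq0$. So $\theta$ is an equation of $U$ in $X_{31}$.

The situation is therefore pulled back along $\theta$ from the projection $(\theta,a,z)\mapsto\theta$, with the complex $\CK^e(a)\otimes\CK^{e'}(\theta+\sum z_i^2-a)[2n]$. Away from the origin, the two divisors have normal crossings relative to the $\theta$-line, so the projection is universally locally acyclic there. This proves goodness. By Lemma \ref{lem_good}, it remains to compute the local direct image at the origin, one variable at a time. Denote it by $\int$. We claim that
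\begin{align}
\int\CK^e(a)\otimes\CK^{e'}(\theta-a)\,da&\cong\CK^{e+e'}(\theta)[-1],\label{eq_beta}\\
\int\CK^e(\theta+z^2)\,dz&\cong\CK^{e+1}(\theta)[-1],\quad\text{with $z\mapsto-z$ acting by $-1$.}\label{eq_gauss}
\end{align}

For \eqref{eq_beta}, compare with the direct image along the whole $a$-line. The sheaf is tame along $a=\infty$, so that direct image commutes with base change, and its only vanishing cycles come from the origin. Its stalk at $\theta=0$ is $R\Gamma(\AAA^1,\CK^{e+e'}(a))=0$. So it agrees with the local direct image. For $\theta\neq0$, substituting $a=\theta a'$ identifies it with $\CK^{e+e'}(\theta)\otimes R\Gamma(\AAA^1,\CK^e(a')\otimes\CK^{e'}(1-a'))$. The last complex is perfect, is concentrated in degree 1, and has Euler characteristic $-1$.

For \eqref{eq_gauss}, the direct image of $\Lambda$ along $b=z^2$ is an extension of $\CK^1(b)$ by $\Lambda$, and $z\mapsto-z$ acts on the quotient by $-1$. The subsheaf contributes $\int\CK^e(\theta+b)\,db=0$, and the quotient is computed by \eqref{eq_beta}.
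\end{proof}

Fix transversal $\pi_1,\pi_2$ and a kernel $K$. For a germ $F$ at $x_1$, put $TF=K_y\circ F$. This is a complex on $X_{2,(x_2)}$ with zero stalk at $x_2$. The variety $\widetilde U$ of nonzero vectors in $\CL$ is \'etale over both $T^*X_i$. So a cycle $\zeta$ of dimension $m$ on $U$ has a local intersection number $(\zeta,db)_y$ with an admissible function $b$ on $X_2$ such that $db(x_2)$ lies on the line $\xi_2(y)$: intersect the cone over $\zeta$ with the graph of $db$.

\begin{lemma}\label{lem_local}
Let $L=ss(F)$. If $y\notin L$, then $TF=0$. If $\pi_2$ is generic for $L$ at $y$, then $(K_y,F)$ is good. If moreover $F$ is perverse, then $TF\in\CP(\xi_2(y))$, and
\[
(cc(TF),db)_y=(cc(F),db)_y
\]
for every such $b$ which is admissible for both cycles.
\end{lemma}

\begin{proof}
Let $f:Z\to X_2$ be the projection and $A=\CK^e(\phi)\otimes F[n]$, so that $TF=f_{(y)*}A$. As $d_2\phi\neq0$, $Z$ is locally $\AAA^1\times\AAA^m\times X_1$, with $A=\CK^e[1]\boxtimes\Lambda[m]\boxtimes F$. So $A$ is perverse if $F$ is. By (S2), $SS(A)$ consists of the covectors $a\,d\phi+\eta$, with $a\phi=0$ and $\eta\in SS(F)$.

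Such a covector is the pullback of a nonzero covector on $X_2$ exactly when $a\neq0$, its base point lies on $U$, and $\eta=-a\,d_1\phi$. These covectors form the cone over $L$ in $\widetilde U$. So $f$ is universally locally acyclic for $A$ outside $L$. The first two assertions follow, and in the good case $TF$ is constructible.

Let $F$ be perverse. For any function $b$ vanishing at $x_2$, the definitions give a Galois equivariant isomorphism
\begin{equation}\label{eq_phi}
\varphi_b(TF)\cong\varphi_{b\circ f}(A),
\end{equation}
with $\varphi$ as in the Appendix. Prescribe $db(x_2)\neq0$, and choose $b$ admissible for $SS(TF)$ and for the cone over $L$. If $db(x_2)$ is not on the line $\xi_2(y)$, the right side vanishes. Otherwise $b\circ f$ is admissible for $SS(A)$, and the right side lies in degree 0. By Lemma \ref{lem_test}, $ss(TF)\cap P^*_{x_2}X_2\subseteq\{\xi_2(y)\}$, and $\pH^i(TF)$ is constant for $i\neq0$. Lemma \ref{lem_germs}.1 gives $TF\in\CP(\xi_2(y))$.

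By (S2), the part of $CC(A)$ with $a\neq0$ is the pullback of $CC(F)$ along $\eta$, on the smooth variety of triples $(y',a,\eta)$ with $y'\in U$, $a\neq0$, $\eta\in T^*_{\pi_1(y')}X_1$. The graph of $d(b\circ f)$ is cut out by $\eta+a\,d_1\phi=0$ and $a\,d_2\phi=db$. The first $n$ equations cut out $\widetilde U$ transversally, and restrict the cycle to the cone over $cc(F)$. Hence $(CC(A),d(b\circ f))_y=(cc(F),db)_y$. The last assertion now follows from \eqref{eq_phi} and the Milnor formula.
\end{proof}

\begin{proposition}\label{prop_transform}
Let $L\subseteq U$ be closed, and let $\pi_2$ be generic for $L$.

1) If $F$ is perverse on $X_1$ and $ss(F)\subseteq L$, then $K\circ q^*F$ is a microsheaf for $\pi_2$ with cycle $cc(F)$.

2) The functor $K\circ-$ is an exact functor $\CM_{\pi_1,L}\to\CM_{\pi_2,L}$ preserving $cc$. It turns every presentation $q^*G\to M$ into an isomorphism.
\end{proposition}

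\begin{proof}
By Lemma \ref{lem_local}, $K\circ-$ turns presentations into isomorphisms. So 2) follows from 1); exactness holds because a short exact sequence gives a distinguished triangle of complexes in degree $-n$.

For 1), we may take $L=ss(F)$. The fibres of $M=K\circ q^*F$ lie in the categories $\CP$, and vanish outside $L$. We construct a presentation near $y\in L$. Keep the notation $f:Z\to X_2$ and $A$, and put $B=X_2$, $x=x_2$. After localising $B$ and $Z$, we may assume that $L\to B$ is finite with $y$ the only point over $x$, that $\xi_2$ embeds $L$ in $P^*B$, and that $L=\xi_2^{-1}\xi_2(L)$. As $A|_U=0$, $M$ is the restriction of the vanishing cycles $\Phi_fA$ to $B\al U$.

Extend $f$ to a proper map $\bar f:\bar Z\to B$, extend $A$ by zero to $\bar A$, and put $E=\bar f_*\bar A$. The complex $\Phi_{\bar f}\bar A$ is supported over the disjoint closed subsets $L$ and $\bar Z-Z$, and splits accordingly. By (V4), we get a decomposition $\Phi_{\mathrm{id}}E=N\oplus N'$ on $B\al B$, where $N$ is the direct image of $M|_{B\al L}$. For $x'\in B$ we have
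\[
(\Phi_{\mathrm{id}}E)_{x'}=\overline{E_{(x')}},\qquad N_{x'}=\bigoplus_{y'\in L,\ y'\mapsto x'}M_{y'}.
\]

Spread out $N_x=M_y$ and $N'_x$ to $G$ and $G'$. Near $x$ we obtain maps $q^*G\to N$, $q^*G'\to N'$, and a map $E\to G\oplus G'$ with locally constant cone. By (V3), their composite is the canonical map $q^*E\to\Phi_{\mathrm{id}}E$ near $x$. The fibres of the canonical map have constant cones. Hence so do the maps $(G\oplus G')_{(x')}\to N_{x'}\oplus N'_{x'}$, and so does the direct summand $G_{(x')}\to N_{x'}$.

By adjunction we get $q^*G\to M$. The germs $M_{y'}$ over $x'$ have their singular supports at distinct points of $P^*_{x'}B$. So $G_{(x')}\to M_{y'}$ is a microlocal isomorphism at $\xi_2(y')$ for $y'\in L$. Also $ss(G)\subseteq L$, so the same holds for $y'\notin L$. This is a presentation.

Both $cc(M)$ and $cc(F)$ are supported on $L$. Applying Lemma \ref{lem_local} at a point which lies on only one component of $L$ shows that their multiplicities along that component agree.
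\end{proof}

Write $T^e_{ji}$ for the functor on germs at $y$ given by a kernel of type $e$. Suppose $\pi_1,\pi_2,\pi_3$ are pairwise transversal and $\pi_2$ is generic for $ss(F)$. By Lemmas \ref{lem_phase} and \ref{lem_local}, two contractions give
\begin{equation}\label{eq_comp}
T^{e'}_{32}T^e_{21}F\cong T^{e+e'+m}_{31}F.
\end{equation}

\begin{lemma}\label{lem_inverse}
Let $\pi_1$ be generic for a closed subset $L$ of dimension at most $m$, and let $P\in\CP(\xi_1(y))$ have $ss(P)\subseteq L$. Let $\pi_2$ be any polarisation. Near $y$ there is a polarisation $\pi_3$, generic for $L$ and transversal to $\pi_1$ and $\pi_2$, such that $T^0_{13}T^0_{31}P\cong P$.
\end{lemma}

\begin{proof}
Spread $P$ out to an affine neighbourhood $V$ of $x_1$. It is locally constant outside a closed subset $D$ of dimension less than $n$. Take a finite dimensional space of functions vanishing at $x_1$ which generates $\CO(V)$ and surjects onto the 1-jets at every other point. A general $n$-tuple of its elements defines a finite map $h:V\to\AAA^n$, by Noether normalisation. By a dimension count, $h$ is \'etale along $h^{-1}(0)$, and $h^{-1}(0)\cap D\subseteq\{x_1\}$.

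Choose linear coordinates $(t,u)$ with $\xi_1(y)=[dt]$, and take $\pi_3=\pi_Q$ as in Lemma \ref{lem_generic}. Compose $h$ with $(t,u)\mapsto(t-Q(u),u)$. Then $\pi_1$ and $\pi_3$ are locally the two projections of the incidence variety $I\subseteq\PP^n\times\PP^{n\vee}$. Let $F$ be any extension of $h_*P$ to $\PP^n$. Its germ at $0$ is the sum of $P$ and a constant germ.

Let $R=\pi_{3*}\pi_1^*[m]$ be the Radon transform. Restriction to $I_{(y)}$ and the boundary map $\Lambda_I[m]\to\CK^0(\phi)[n]$ give
\[
(RF)_{(x_3)}\longrightarrow\pi_{3,(y)*}\pi_1^*F[m]\longrightarrow T^0_{31}F.
\]
The second map has constant cone, because the projection $\PP^n\times\PP^{n\vee}\to\PP^{n\vee}$ is universally locally acyclic for the pullback of $F$. We claim that the first is a microlocal isomorphism at $y$. Let $b$ be admissible for its cone, with $db(x_3)$ on the line $\xi_3(y)$. At a point $y'\neq y$ of $\pi_3^{-1}(x_3)$, the covector $d(b\circ\pi_3)$ does not lie in $\CL$, hence not in $\pi_1^*\Omega^1_{\PP^n}$. So on this fibre the vanishing cycles of $\pi_1^*F$ for $b\circ\pi_3$ are supported at $y$. By proper base change, the first map induces an isomorphism on $\varphi_b$. Lemma \ref{lem_test} proves the claim.

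Consequently $ss(RF)\subseteq L$ near $y$, and $T^0_{13}(RF)\cong T^0_{13}T^0_{31}P$. The same argument, for $RF$ and the dual transform $R^\vee$, gives a microlocal isomorphism $(R^\vee RF)_{(0)}\to T^0_{13}T^0_{31}P$. There is a map $F\to R^\vee RF$ with locally constant cone (\cite{Bry}, see \cite[1.6]{Bei}). We obtain a microlocal isomorphism $P\to T^0_{13}T^0_{31}P$ at $y$. Both sides lie in $\CP(\xi_1(y))$, so its cone is zero.
\end{proof}

\begin{theorem}\label{thm_equiv}
1) For every polarisation, $\CM_{\pi,y}\to\CP(\xi(y))$ is an equivalence.

2) Let $\pi_1,\pi_2$ be transversal, and generic for a closed subset $L$ of dimension at most $m$. For every kernel $K$, the functor $K\circ-:\CM_{\pi_1,L}\to\CM_{\pi_2,L}$ is an equivalence of stacks.
\end{theorem}

\begin{proof}
In the situation of 2), let $\CP_i\subseteq\CP(\xi_i(y))$ be defined by $ss\subseteq L$. The functors $T^e_{21}$ and $T^e_{12}$ between $\CP_1$ and $\CP_2$ are exact and preserve $cc$, so they are faithful. Given $P\in\CP_1$, take $\pi_3$ as in Lemma \ref{lem_inverse}. By \eqref{eq_comp},
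\[
T^e_{12}T^e_{21}P\cong T^0_{13}T^{e+m}_{32}T^e_{21}P\cong T^0_{13}T^0_{31}P\cong P.
\]
The same holds with 1 and 2 exchanged, so both functors are essentially surjective. The Hom groups between germs are finite. The injections
\[
\Hom(P,P')\to\Hom(T^e_{21}P,T^e_{21}P')\to\Hom(T^e_{12}T^e_{21}P,T^e_{12}T^e_{21}P')
\]
begin and end with groups of the same order, so they are bijections. Hence $T^e_{21}$ is an equivalence.

For 1), let $P\in\CP(\xi(y))$. Put $\pi_2=\pi$ and $L=ss(P)$, and choose $\pi_1$ by Lemma \ref{lem_generic}. Then $P\cong T^0_{21}F$ for a perverse germ $F$. It is therefore the fibre of a microsheaf, by Proposition \ref{prop_transform}.1. Full faithfulness was proved in Proposition \ref{prop_chart}. Now the functor in 2) is an equivalence on the stalks at all closed points, hence an equivalence.
\end{proof}

\section{The normalisation of the kernels}\label{sec_norm}
In this section we allow families over a smooth variety $S$. All varieties are then smooth over $S$, and differentials and products are relative to $S$. The definition of kernels and the proof of Lemma \ref{lem_phase} are unchanged. By Lemma \ref{lem_good}, the composition of kernels commutes with base change in $S$.

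\begin{definition}
A \underline{chart} is a pair $c=(\pi,\omega)$ consisting of a polarisation $\pi:U\to X$ and a generator $\omega$ of $\pi^*\Omega^n_X$, called its volume form.
\end{definition}

Let $c_1,c_2$ be transversal charts, and let $\phi$ be a local equation of $U$ in $X_{21}$. Put
\[
D(\phi)=\det\begin{pmatrix}0&\partial_1\phi\\ \partial_2\phi&\partial_2\partial_1\phi\end{pmatrix}\bigg|_U,
\]
where $\partial_i$ denotes the partial derivatives in coordinates on $X_i$. This is a well defined section of $\pi_2^*\Omega^n_{X_2}\otimes\pi_1^*\Omega^n_{X_1}$. Row and column operations give $D(w\phi)=w^{n+1}D(\phi)$ for a unit $w$. If $\phi=s-f(u,x_1)$, then
\begin{equation}\label{eq_D}
D(\phi)=\pm\det\frac{\partial(f,\partial_uf)}{\partial x_1},
\end{equation}
which is invertible because $\xi_2$ is \'etale. Define
\[
K^0_{21}=q^*\CK^{n+1}(\phi)\otimes\tau^*\CK\big(D(\phi)/\omega_2\omega_1\big).
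\]
A local square root of $w$ identifies the sheaves defined by $\phi$ and $w\phi$. Changing its sign multiplies each factor by $(-1)^{n+1}$, so the identification is canonical. Thus $K^0_{21}$ is globally defined, and $K^0_{21}[n]$ is a kernel of type $n+1\equiv m$. It is the Kummer sheaf of the Bergman-type expression $D(\phi)\phi^{-n-1}$.

For three pairwise transversal charts, Lemma \ref{lem_phase} gives a rank one local system $\CT_{321}$ on $U$ with
\[
K^0_{32}\circ K^0_{21}=K^0_{31}\otimes\tau^*\CT_{321}[-n].
\]
If each $\omega_i$ is multiplied by a unit $w_i$, local square roots of the $w_i$ identify the new kernels with the old ones. Each root occurs in two of the three kernels. So $\CT_{321}$ is canonically independent of the volume forms.

We will trivialise it by degenerating to a linear situation. Let $W$ be a vector bundle on $S$ with a non-degenerate alternating form taking values in a line bundle $N$. Then $W\times N$ has the contact form $dz+\frac12\langle w,dw\rangle$. A Lagrangian subbundle $\fl$ defines the polarisation whose fibres are the sets $\{(w+l,\ z-\frac12\langle w,l\rangle):l\in\fl\}$. We call such families and polarisations \underline{linear}.

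Let $U\to S$ be any contact family with a section $o$. Let $I_1$ be the ideal of $o$, and let $I_2\subseteq I_1$ consist of the functions whose differential along $o$ lies in $\CL$. Its \underline{degeneration} is the family
\[
U^\dagger=\mathrm{Spec}\ \CO_U[\lambda,\lambda^{-1}I_1,\lambda^{-2}I_2]\longrightarrow S\times\AAA^1.
\]
For a polarisation $\pi$, the same formula along $\pi\circ o$ defines $X^\dagger$ and $\pi^\dagger:U^\dagger\to X^\dagger$. Choose coordinates $(t,u)$ on $X$ and $(t,u,v)$ on $U$, vanishing along $o$, with $dt$ generating $\CL$ there. The degeneration replaces them by $(t/\lambda^2,u/\lambda,v/\lambda)$. So near the extended section, $\lambda^{-2}\alpha$ is a contact form, $\pi^\dagger$ is a polarisation, and $\lambda^{-n-1}\omega$ is a volume form. Transversality is preserved. Over $\lambda\neq0$, the family and its polarisations are constant.

The fibre at $\lambda=0$ is canonically linear, with $W=o^*\CH$, $N=o^*\CL^{-1}$ and Lagrangians $o^*\fl$. Indeed, it is an affine space with coordinates $w_i$ of weight 1 and $z$ of weight 2, and with contact form $dz+\sum a_{ij}w_i\,dw_j$. There is a unique change of $z$ by a quadratic form which makes $(a_{ij})$ antisymmetric. The polarisation is homogeneous. Its coordinates $u$ of weight 1 span the annihilator of $\fl$. Its coordinate $t$ of weight 2 is determined, up to a quadratic form in $u$, by the condition that $dt$ equals the contact form modulo the $du_i$.

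\begin{proposition}\label{prop_trivial}
There is a canonical free $\Lambda$-module $\CT_0$ of rank one, with canonical isomorphisms $\CT_{321}\cong\CT_0$ for all pairwise transversal triples in all families. They are compatible with isomorphisms of triples, with restriction, and with base change.
\end{proposition}

\begin{proof}
Replacing $U\to S$ by $U\times_SU\to U$ with its diagonal section, we reduce to trivialising $o^*\CT_{321}$ for a family with a section. The degeneration gives a local system on $S\times\AAA^1$ which is identified over $S\times\Gm$ with the pullback of $o^*\CT_{321}$. As $S\times\AAA^1$ is normal, this identification extends uniquely. It remains to treat linear triples, with $o$ the zero section.

Locally on $S$, a linear triple is $W=\fl_1\oplus\fl_2$ with $\fl_3$ the graph of a non-degenerate quadratic form. So it is locally isomorphic to the standard triple, given in Darboux coordinates by
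\[
\pi_1=(s',v')=\pi_{Q=0},\qquad\pi_2=(t,u),\qquad\pi_3=(s'',v'')=\pi_Q,\quad Q=\textstyle\sum u_i^2.
\]
Let $\CT_0$ be the stalk of $\CT_{321}$ at the origin for this triple. We must show that its automorphism group acts trivially on $\CT_0$. That group is the group $\Gm\cdot O_m$ of similitudes of $Q$. By compatibility with base change, the action is locally constant on the group. So it suffices to consider the reflection $\sigma$ which negates the first components of $u$ and $v$.

Use the equations
\[
\phi_{21}=t-s'-u\cdot v',\qquad\phi_{32}=s''+u\cdot v''+Q(u)-t,\qquad\phi_{31}=s''-s'-\tfrac14Q(v''-v').
\]
They are fixed by $\sigma$. We have $\phi_{21}+\phi_{32}=\phi_{31}+Q(z)$, with $z=u+\frac12(v''-v')$, and $\sigma$ negates $z_1$ only. Write $D_{ji}=D(\phi_{ji})$. Then $\CT_0$ is the tensor product of two lines.

The first line compares the composite of $\CK^{n+1}(\phi_{32})$ and $\CK^{n+1}(\phi_{21})$ with $\CK^{n+1}(\phi_{31})$. By \eqref{eq_gauss}, $\sigma$ acts on it by $-1$.

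The second line is the stalk of $\CK(D_{32}D_{21}/D_{31}\omega_2^2)$. Multiplication by $\omega_2$ identifies the double cover defining it with the set of square roots, in $\Omega^n_{X_2}$, of the element $D_{32}D_{21}/D_{31}$ of $(\Omega^n_{X_2})^{\otimes2}$. This identification is compatible with the above changes of volume forms. Now $\sigma$ fixes that element, and acts on $\Omega^n_{X_2}$ at the origin by $-1$. It therefore exchanges the two roots, and acts on the second line by $-1$. So $\sigma$ acts trivially on $\CT_0$.
\end{proof}

Define the \underline{canonical kernel} by $K_{21}=K^0_{21}\otimes\CT_0^{-1}[n]$. The proposition gives isomorphisms
\[
\kappa:K_{32}\circ K_{21}\xrightarrow{\ \sim\ }K_{31}.
\]
They commute with base change, and with the identifications attached to changes of volume forms. Write $T_{21}=K_{21}\circ-$.

\begin{proposition}\label{prop_assoc}
Let $c_1,\dots,c_4$ be pairwise transversal charts.

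1) The two isomorphisms $[K_{43},K_{32},K_{21}]\to K_{41}$ induced by $\kappa$ are equal.

2) Let $S=\mathrm{Spec}\,k$. Let $N$ be a microsheaf for $c_1$, or $q^*F$ for a perverse sheaf $F$ on $X_1$. Assume $c_2,c_3,c_4$ are generic for the support of $N$, respectively for $ss(F)$. Then $\kappa$ induces $T_{32}T_{21}N\cong T_{31}N$, and the two resulting isomorphisms $T_{43}T_{32}T_{21}N\to T_{41}N$ are equal.
\end{proposition}

\begin{proof}
Consider the convolution of the canonical kernels along a chain of pairwise transversal charts. The inverse of a contraction, followed by $\kappa$, is an isomorphism which omits one interior chart. Omissions of non-adjacent charts commute.

For a chain of four, omitting $c_2$ and then $c_3$ is $\epsilon$ times omitting $c_3$ and then $c_2$, where $\epsilon$ is a locally constant function $U\to\Lambda^\times$. It does not depend on the volume forms, and is compatible with base change. By degeneration, its value at any point equals its value at the origin for some linear quadruple. Linear quadruples in a fixed $W$ form a family over an open subset of the fourth power of the Lagrangian Grassmannian, which is connected. So $\epsilon$ is a universal constant. Since nested contractions compose, the same constant governs the omission of two adjacent charts in any longer chain.

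Take a chain $c_0,\dots,c_4$, which exists by Lemma \ref{lem_generic}. Let $(ijl)$ be the isomorphism onto $K_{40}$ which omits $c_i$, then $c_j$, then $c_l$. We have
\begin{gather*}
(123)=\epsilon\,(132)=\epsilon\,(312)=\epsilon^2(321),\\
(123)=\epsilon\,(213)=\epsilon^2(231)=\epsilon^3(321).
\end{gather*}
Hence $\epsilon=1$, which is 1).

In 2), the first isomorphism comes from the contractions of two good pairs. Each of the two isomorphisms to be compared is the contraction to $[K_{43},K_{32},K_{21},N]$, followed by the omission of $c_2$ and $c_3$ in one of the two orders. They agree by 1).
\end{proof}

\section{Proof of the main theorem}\label{sec_proof}
Let $Y$ be a contact variety, and let $L\subseteq Y$ be closed of dimension at most $m$. An \underline{$L$-chart} is a chart on a variety \'etale over $Y$ which is generic for the preimage of $L$. Call a class $\CC$ of $L$-charts \underline{ample} if it is stable under restriction and if, given finitely many charts near a point, some member of $\CC$ near that point is transversal to them all. By Theorem \ref{thm_darboux} and Lemma \ref{lem_generic}, the class of all $L$-charts is ample. So is the class of $L$-charts transversal to finitely many given charts on $Y$.

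\begin{definition}
A \underline{$\CC$-system} consists of an object $M_c$ of $\CM_{c,L}$ for each $c\in\CC$, and an isomorphism $\rho_{bc}:T_{bc}M_c\to M_b$ for each transversal pair in $\CC$ on the same variety. These data are required to be compatible with restriction. For every pairwise transversal triple, they must satisfy $\rho_{ac}\circ\kappa=\rho_{ab}\circ T_{ab}(\rho_{bc})$.
\end{definition}

As each $\CM_{c,L}$ is a stack, $\CC$-systems form a stack on $Y$.

\begin{lemma}\label{lem_glue}
Let $\CC$ be ample, and let $c\in\CC$ be a chart on $U$. Then $M\mapsto M_c$ is an equivalence from the stack of $\CC$-systems on $U$ to $\CM_{c,L}$.
\end{lemma}

\begin{proof}
We work locally. For a chart $d\in\CC$, call $a\in\CC$ auxiliary if it is transversal to $c$ and $d$. Any finite set of auxiliary charts has a common transversal which is auxiliary.

Let $M,N$ be systems and $f_c:M_c\to N_c$ a morphism. We are forced to define $f_d$ by transporting $f_c$ along $\rho_{ac}$ and then $\rho_{da}$, for an auxiliary $a$. If $a,b$ are auxiliary and transversal, the relations for the triples $(c,a,b)$ and $(a,b,d)$ show that they give the same $f_d$. Two arbitrary choices are compared through a third. The relation for $(a,d,d')$ shows that $f_d$ and $f_{d'}$ are compatible with $\rho_{d'd}$. For $d=c$ we recover $f_c$: by the relations for $(a,c,b)$ and $(c,a,b)$, the new and the old morphism have the same image under the equivalence $T_{bc}$ of Theorem \ref{thm_equiv}. This proves full faithfulness.

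Now let $P$ be an object of $\CM_{c,L}$, and put $M^a_d=T_{da}T_{ac}P$. For transversal auxiliary charts $a,b$, define $g_{ba}:M_d^a\to M_d^b$ by
\[
M^a_d\xleftarrow{\ \kappa\ }T_{db}T_{ba}T_{ac}P\xrightarrow{\ \kappa\ }M^b_d.
\]
Let $a,b,a'$ be pairwise transversal. By Proposition \ref{prop_assoc}.2, the object $T_{da'}T_{a'b}T_{ba}T_{ac}P$ has well defined isomorphisms to $M^a_d$, $M^b_d$ and $M^{a'}_d$, and they induce the maps $g$. Hence $g_{a'b}\,g_{ba}=g_{a'a}$.

For arbitrary auxiliary $a,b$, put $g_{ba}=g_{a'b}^{-1}\,g_{a'a}$, where $a'$ is transversal to both. Passing through a further common transversal shows that this is independent of $a'$ and is a cocycle. So the $M^a_d$ glue to a microsheaf $M_d$.

For transversal $d,d'$, $\kappa$ gives $T_{d'd}M^a_d\to M^a_{d'}$. Proposition \ref{prop_assoc}.2 for $(a,b,d,d')$ shows that these maps glue to $\rho_{d'd}$. The same proposition for $(a,d,d',d'')$ gives the required relation. Finally, if $b$ is transversal to $c$, then locally $T_{bc}M_c\cong M_b\cong T_{bc}P$, so $M_c\cong P$. A fully faithful and locally essentially surjective morphism of stacks is an equivalence.
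\end{proof}

Let $\muP_L(Y)$ be the category of systems for the class of all $L$-charts. By the lemma, any ample subclass gives an equivalent category. For $L\subseteq L'$, the $L'$-charts form such a subclass. So $\muP_L(Y)$ embeds in $\muP_{L'}(Y)$ as the full subcategory of objects supported in $L$. For $U$ \'etale over $Y$, define
\[
\muP_Y(U)=\varinjlim_{L\subseteq U}\muP_L(U).
\]
This is a stack, because the support of an object with descent data descends.

A perverse sheaf on $X$ \underline{twisted by half-forms} is a collection of perverse sheaves $F_\omega$, one for each volume form $\omega$ on a variety \'etale over $X$. They are compatible with restriction, and come with transitive isomorphisms $F_{w\omega}\cong F_\omega\otimes\CK(w)$ for units $w$. A square root of $\Omega^n_X$ identifies such collections with ordinary perverse sheaves.

\begin{theorem}\label{thm_text}
The stack $\muP_Y$ has the properties listed in Theorem \ref{thm_main}.
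\end{theorem}

\begin{proof}
The category $\muP_Y(U)$ depends only on the contact variety $U$, which gives the compatibility with contact maps. The functors $T_{bc}$ are exact, so kernels and cokernels can be formed chart by chart, and the category is abelian.

1) By Proposition \ref{prop_transform}, the cycles $cc(M_c)$ agree for transversal charts, hence for all charts. They glue to $cc(M)$. Its properties follow from Proposition \ref{prop_chart}.

2) Locally on $X$, choose a volume form $\omega$, and let $c_0$ be the resulting chart on $P^*X$. Put $L=ss(F_\omega)$. For $L$-charts $c$ transversal to $c_0$, put
\[
(\mu F)_c=T_{cc_0}\,q^*F_\omega,\qquad\rho=\kappa.
\]
By Propositions \ref{prop_transform} and \ref{prop_assoc}, this is a system, it is exact in $F$, and its cycle is $cc(F)$. If $\omega$ is replaced by $w\omega$, a square root of $w$ identifies both the kernels and the sheaves. The resulting isomorphism of systems does not depend on the sign of the root. So $\mu$ is globally defined.

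Now let $F$ represent an object of $Perv(X,\xi)$, so that $c_0$ is itself an $L$-chart near $\xi$. By Theorem \ref{thm_equiv}.1, there is a microsheaf $M$ for $c_0$ with fibre $\overline F$ at $\xi$. By Proposition \ref{prop_chart}.2, $F\to\overline F$ extends to a presentation $q^*F\to M$. Each $T_{cc_0}$ turns it into an isomorphism. So $\mu F$ is, functorially in $F$, the system whose $c_0$-component is $M$. The assertion follows from Lemma \ref{lem_glue}, Theorem \ref{thm_equiv}.1, and the equivalence $Perv(X,\xi)\cong\CP(\xi)$.

3) Apply Theorem \ref{thm_darboux} and Lemma \ref{lem_generic} to the support.

4) Locally, $L$ is a fibre of a polarisation. Indeed, choose a polarisation transversal to $L$. It maps $L$ onto a smooth hypersurface $t=0$, and $L$ is its conormal $\{t=v=0\}$, which is a fibre of $\pi_{Q=0}$.

So let $L=\pi_0^{-1}(x_0)$. Then $\pi_0^*\Omega^n_{X_0}|_L$ is the determinant of the conormal bundle of $L$. Choose a chart $c_0=(\pi_0,\omega_0)$ such that $\omega_0|_L$ is the square of a local generator of the dual of the given root. Let $\Lambda_L$ be the image under $\mu$ of the skyscraper sheaf $\Lambda$ at $x_0$. Its component at a chart $c$ transversal to $c_0$ is the restriction of $K_{cc_0}$ to $X_c\times\{x_0\}$.

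On $L$, the determinant in \eqref{eq_D} is that of the map from $T_{x_0}X_0$ to the normal bundle of $L$. So this component depends only on $L$ and $\omega_0|_L$. Let $c_0'$ be another choice with the same restriction. For each pair $b,c$, the two structure maps $\rho_{bc}$ differ by a locally constant function on $L$. Degenerate $c_0,c_0',b,c$ at a point of $L$. Throughout the family, $c_0$ and $c_0'$ have a common fibre with the same volume form, so the function extends to the family. At $\lambda=0$ the two charts become the same linear chart. Hence the function equals 1.

Changing the generator of the root multiplies $\omega_0|_L$ by a unit with a specified square root, which again identifies the systems. So $\Lambda_L$ is globally defined. Send a local system $\mathcal{E}$ on $L$ to the system $\tau^*\mathcal{E}\otimes(\Lambda_L)_c$. Its fibres at points of $L$ have the form $\mathcal{E}_y\otimes\CK^{n+1}(t)[n]$. This gives exactness and the cycle. By Proposition \ref{prop_chart}.2, it also gives full faithfulness.
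\end{proof}

\begin{corollary}\label{cor_qct}
Theorem \ref{thm_qct} holds.
\end{corollary}

\begin{proof}
Choose volume forms near the two base points. By Theorem \ref{thm_main}.2, both categories are equivalent to the category of germs of objects of $\muP$ supported in $L$, compatibly with $cc$.
\end{proof}

\section{Appendix: review of characteristic cycles and vanishing topoi}
\subsection{Singular supports and characteristic cycles}
Let $F$ be a bounded constructible complex on a smooth variety $X$ of dimension $d$. Its irreducible perverse constituents are sheaves over the residue field of $\Lambda$. We define $CC(F)$ as the alternating sum of their characteristic cycles, and compute total dimensions using lengths. The projectivisations $ss(F)$ and $cc(F)$ ignore the zero section.

\begin{itemize}
\item[(S1)] $SS(F)$ is a closed cone of pure dimension $d$. It is the union of the singular supports of the irreducible constituents. It lies in the zero section if and only if $F$ is locally constant. A map to a smooth variety which pulls no nonzero covector back into $SS(F)$ is universally locally acyclic for $F$. See \cite[\S\S1--2]{Bei} and \cite[\S4]{Sai}.
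\item[(S2)] $CC$ is additive. For perverse $F$ it is effective, with support $SS(F)$ (\cite[5.13, 5.14]{Sai}). Over a field of coefficients it commutes with external products (\cite[2.2]{Sai2}).
\end{itemize}

For a function $b$ vanishing at $x$, let $\varphi_b(F)$ be the stalk at $x$ of the vanishing cycles, shifted by $-1$. Call $b$ \underline{admissible} for a closed subset $C\subseteq T^*X$ if, near $db(x)$, the graph of $db$ meets $C$ at most in that point. For a complex, or a cycle on $P^*X$, we apply this to the singular support, or to the cone over the cycle.

\begin{lemma}\label{lem_test}
Let $\eta\in T^*_xX$ be nonzero.

1) If $\dim C\leq d$, there is a function $b$ admissible for $C$ with $db(x)=\eta$.

2) Let $b$ be admissible for $SS(F)$, with $db(x)=\eta$. Then $H^i\varphi_b(F)\neq0$ if and only if $\eta\in SS(\pH^i(F))$. For perverse $F$, the total dimension of $\varphi_b(F)$ is $(CC(F),db)_x$.
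\end{lemma}

\begin{proof}
1) Choose coordinates $z$ with $x$ as their only common zero, and take $b=\eta\cdot z+Q(z)$ for a quadratic form $Q$. At any other point, $db$ takes every value as $Q$ varies, since $p\neq2$. A dimension count shows that the intersection is finite for general $Q$.

2) The vanishing cycles are supported at $x$, and the shifted functor is t-exact (\cite[4.6]{Ill94}). So $H^i\varphi_b(F)=\varphi_b(\pH^i(F))$. The formula for the total dimension is the Milnor formula (\cite[5.9]{Sai}), and (S2) gives the rest.
\end{proof}

\subsection{Vanishing topoi}
We refer to \cite[\S1]{Ill17} and \cite{Org}. For a map of varieties $T\to B$, the topos $B\al T=T\overleftarrow{\times}_BB$ is defined by the site of diagrams $U\to V\leftarrow W$, with $U$ \'etale over $T$ and $V,W$ \'etale over $B$. It is functorial in $T\to B$. It does not change if $B$ is replaced by a variety \'etale over $B$ through which $T$ factors. Its fibre at a point $y\in T$ with image $x$ is $B_{(x)}$, and $(q^*G)_y=G_{(x)}$.

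Let $N$ be a bounded below complex on $B\al T$. A result of Gabber (\cite[1.12]{Ill17}) and passage to the limit give
\[
R\Gamma(B_{(x)}\times_VW,N_y)=\varinjlim_{U\ni y}R\Gamma\big((U\to V\leftarrow W),N\big).
\]
This has the following consequences.

\begin{itemize}
\item[(V1)] $N=0$ if $N_y=0$ for all closed points $y$.
\item[(V2)] For $g:B\to B'$, the direct image along $B\al T\to B'\al T$ has fibres $g_{(x)*}N_y$.
\item[(V3)] For $G$ bounded constructible near $x$, $\varinjlim_{U\ni y}\Hom_{B\al U}(q^*G,N)=\Hom(G_{(x)},N_y)$.
\end{itemize}

For (V1), a section which vanishes in every fibre vanishes on a covering of $U$. For (V2), apply the formula to both topoi. For (V3), the formula is the case $G=j_!\Lambda$ with $j:W\to B$ \'etale, and a general $G$ has a left resolution by sums of these.

For $f:Z\to B$ and a complex $A$ on $Z$, the nearby cycles $\Psi_fA$ on $B\al Z$ have fibres $f_{(z)*}A$. The vanishing cycles $\Phi_fA$ are the cone of $\tau^*A\to\Psi_fA$. They vanish over the open set where $f$ is universally locally acyclic. Proper base change takes the following form (\cite[\S10]{Org}).

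\begin{itemize}
\item[(V4)] If $f$ is proper, the direct image of $\Phi_fA$ along $B\al Z\to B\al B$ is $\Phi_{\mathrm{id}}(f_*A)$. If $f$ is finite, the fibre at $x$ of the direct image of any $N$ is $\bigoplus_{z\mapsto x}N_z$.
\end{itemize}

Call a bounded constructible $A$ \underline{good} for $f$ at $z$ if, near $z$, $f$ is universally locally acyclic for $A$ outside a closed subset which is quasi-finite over $B$.

\begin{lemma}\label{lem_good}
If $A$ is good for $f$ at $z$, then $f_{(z)*}A$ is constructible, and its formation commutes with every base change $B'\to B$, localised at a point over $f(z)$. Moreover, $f_{(z)*}(f^*C\otimes A)\cong C\otimes f_{(z)*}A$ for every bounded constructible $C$, provided that $A$ or $C$ has finite Tor-dimension.
\end{lemma}

\begin{proof}
The first statement is Deligne's theorem on isolated singularities; see \cite[6.1]{Org} and \cite[2.8]{Sai}. It gives the projection formula for $C=g_*\Lambda$ with $g$ finite. By Zariski's main theorem, the formula then holds for $C=j_!\Lambda$ with $j$ \'etale. The general case follows by a left resolution, as $f_{(z)*}$ has finite cohomological dimension.
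\end{proof}

\end{document}
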